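\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}

\title[KAM tori of positive Gibbs measure]{Full dimensional KAM tori of positive Gibbs measure for the cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

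\begin{abstract}
We consider the equation
\[
\ii u_t-u_{xx}+V*u+\epsilon|u|^2u=0,\qquad x\in\T=\mathbb R/2\pi\Z,
\]
where $V*$ is a Fourier multiplier with symbol $V_n\in[-1,1]$. We prove that for every small $\epsilon\ne0$ and almost every $V$, it has full dimensional KAM tori with actions $I_n\asymp|n|^{-2}$, and that full dimensional KAM tori fill a set of positive Gibbs measure. Consequently the Gibbs measure is not ergodic, even after conditioning on mass and momentum. For this equation, this answers Kuksin's question on tori with polynomial decay, at the decay rate of thermal equilibrium. The main difficulty is that the total width of the resonances is scale critical at this rate.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper concerns the cubic nonlinear Schr\"odinger equation (NLS) on the circle,
\begin{equation}\label{nls}
\ii u_t-u_{xx}+V*u+\epsilon|u|^2u=0,\qquad \widehat{(V*u)}_n=V_n\widehat u_n .
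\end{equation}
The symbol $V$ ranges over $[-1,1]^{\Z}$, with the uniform product probability $dV$. For $u=\sum q_ne^{\ii nx}$ the equation reads $\dot q_n=\ii\,\partial H/\partial\bar q_n$, where
\[
H=\sum_n(n^2+V_n)|q_n|^2+\frac\epsilon2\sum_{n_1-n_2+n_3-n_4=0}q_{n_1}\bar q_{n_2}q_{n_3}\bar q_{n_4}.
\]
It is globally well posed in $L^2$, with uniqueness in $C_tL^2_x\cap L^4_{t,x,\mathrm{loc}}$ \cite{B93}; the bounded term $V*u$ does not affect the proof.

The first KAM theorems for NLS gave tori of finite dimension, see for example \cite{KP}. Kuksin \cite[Problem 7.1]{K} then raised the following question.
\vskip6pt
{\it Do tori on which all modes are excited survive when the actions $I_n$ decay only like a power of $|n|$?}
\vskip6pt
For the quintic NLS with a multiplier, Bourgain \cite{B05} obtained full dimensional tori with $I_n\asymp e^{-r|n|^{1/2}}$. Cong--Liu--Shi--Yuan \cite{CLSY} replaced $1/2$ by any exponent in $(0,1)$, and Cong--Mi--Shi--Wu \cite{CMSW} allowed the nonlinearity to depend on $x$. Cong \cite{C} reached $e^{-r(\log|n|)^a}$ with $a>2$, which is the slowest rate recorded in the recent account \cite{TL}. Biasco--Corsi--Gentile--Procesi \cite{BCGP} showed that such tori are typical among small Gevrey data. The Sobolev tori of Biasco--Massetti--Procesi \cite{BMP} are built on a sparse set of modes. Without external parameters, there are infinite dimensional tori \cite{BGR2} and full dimensional tori \cite{BP}, with extremely fast decay. In the negative direction, Tong--Li \cite{TL} constructed Diophantine multipliers for which certain polynomially decaying tori of the quintic NLS do not persist.

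The power of most interest is $I_n\asymp|n|^{-2}$, because it is the decay under the Gibbs measure of Lebowitz--Rose--Speer \cite{LRS}. Bourgain \cite{B94} proved that this measure is invariant. These authors also asked a second question (see \cite{OQ}).
\vskip6pt
{\it Is the Gibbs measure ergodic, once mass and momentum are fixed?}
\vskip6pt
For $V=0$, equation \eqref{nls} is integrable \cite{GK}. Outside the integrable case, the results we know on conservation of the actions for Gibbs data, such as \cite{BMT}, hold for finite times. We answer both questions for \eqref{nls} with small $\epsilon$ and typical $V$. Integrability is not used.

The statement requires two definitions. We fix a parameter $L\ge4$ and write $\la n=L+|n|$.

\begin{defn}
Let $\PP_{V,L}$ be the law of $\sum q_ne^{\ii nx}$ when the $q_n$ are independent centered complex Gaussians with $\E|q_n|^2=(n^2+V_n+L^2)^{-1}$. For $\epsilon>0$, the Gibbs measure $\mathsf G_V$ is the probability proportional to $\exp(-\frac\epsilon2\int|u|^4\frac{dx}{2\pi})\,d\PP_{V,4}$. For $\epsilon<0$ we insert the usual cutoff $\sum|q_n|^2\le B$, with any fixed $B>0$.
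\end{defn}

Changing $L$ changes only the chemical potential, so the measures $\PP_{V,L}$, $L\ge4$, are mutually equivalent. By rescaling $u$, small $|\epsilon|$ is the same as low temperature.

\begin{defn}\label{torus}
A \emph{full dimensional KAM torus} with actions $I_n>0$ and error $\delta$ is the image of a continuous injective map $U:\T^{\Z}\to H^{2/5}(\T)$ with two properties.
\begin{itemize}
\item[(1)] There are rationally independent frequencies $\omega_n$, with $|\omega_n-n^2-V_n|\le\delta$, such that $t\mapsto U(\theta+\omega t)$ solves \eqref{nls} for every $\theta$.
\item[(2)] The Fourier coefficients of $U(\theta)$ satisfy, for all $n$ and $\theta$,
\[
\big|U_n(\theta)-\sqrt{I_n}\,e^{\ii\theta_n}\big|\le\delta\big(\sqrt{I_n}+\la n^{-5/4}\big).
\]
\end{itemize}
\end{defn}

Every solution on such a torus is almost periodic in time and equidistributed on the torus.

\begin{thm}\label{main}
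There are absolute constants $\epsilon_0,c>0$ such that the following holds for $0<|\epsilon|\le\epsilon_0$ and $L\ge4$, with $\delta=(|\epsilon|/L)^c$.
\begin{itemize}
\item[(1)] Let $\frac12\le\la n^2I_n\le2$ for all $n$. For a set of $V$ of measure at least $1-\delta$, equation \eqref{nls} has a full dimensional KAM torus with actions $I$ and error $\delta$.
\item[(2)] There is a Borel set $\cK\subset[-1,1]^{\Z}\times L^2(\T)$, with sections $\cK_V$, such that
\[
\int\PP_{V,L}(\cK_V)\,dV\ge1-\delta
\]
and every $u\in\cK_V$ lies on a full dimensional KAM torus of \eqref{nls} with error $\delta$.
\end{itemize}
\end{thm}

\begin{thm}\label{gibbs}
Let $0<|\epsilon|\le\epsilon_0$. For almost every $V$:
\begin{itemize}
\item[(1)] equation \eqref{nls} has a full dimensional KAM torus on which $|q_n|^2\asymp(1+|n|)^{-2}$;
\item[(2)] full dimensional KAM tori cover a set of positive measure for $\mathsf G_V$;
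\item[(3)] there is a flow invariant function which is not $\mathsf G_V$-a.e.\ equal to a function of the mass $\sum|q_n|^2$ and the momentum $\lim_{K\to\infty}\sum_{|n|\le K}n|q_n|^2$. Thus $\mathsf G_V$ is not ergodic, and fixing mass and momentum does not restore ergodicity.
\end{itemize}
For $\epsilon>0$, the Gibbs measure of the set in {\rm(2)} is at least $1-C\epsilon^c$ on average over $V$.
\end{thm}

\begin{rem}
The tori in Theorem \ref{main}(1) have infinite energy, and their points are not in $H^{1/2}$. The proof uses the cubic power, conservation of momentum and the smallness of $\epsilon$. We claim nothing about the quintic equation of \cite{B05,CMSW}.
\end{rem}

The proof is guided by Chirikov's heuristic \cite{Ch}: a resonant term of size $a$ destroys a proportion $\sqrt a$ of the tori. When $I_n\asymp|n|^{-2}$, raising the order of perturbation theory by one multiplies the sum of these square roots by a scale invariant factor. So we cannot lose a power of $|n|$ at each order. We proceed in three steps.

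First, we remove the nonresonant terms of all orders, in a scale invariant $\ell^\sigma$ norm with $\sigma<1$ (Section 2). Second, H\"older's inequality and a lattice point count bound the remaining terms by a summable weight (Lemma \ref{initial}). Third, we run a KAM scheme which never divides by a small divisor. A nearly resonant term is kept until the scale $2^{-s}$ drops below its divisor, and the weight of the terms kept is controlled in expectation. The transformations preserve volume, which gives the measure estimate.

Several ingredients come from earlier work. Norms that control slices of fixed linear frequency appear in \cite{BGR1}, and Wick ordering is used to gain smoothing in \cite{BGR2}. Elimination by the size of the divisor is in the spirit of \cite{BGK}, and our Gaussian cutoff is that of Wegner's flow \cite{W}. Fractional moments and probabilistic multiscale bounds are familiar from localization theory \cite{AM,Im}.

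Throughout, $C$ denotes absolute constants, $\epsilon_0$ is small in terms of them, and
\[
\beta=|\epsilon|/L,\qquad\tau=10^{-3},\qquad\sigma=1-\tau,\qquad\kappa=3/5,\qquad[x]=1+|x|.
\]

\section{Birkhoff normal form}

\subsection{Notation and the norm of a Hamiltonian}
We truncate to the modes $\Lambda=\{|n|\le D\}$ and prove estimates that are uniform in $D$. In the variables $z=\sqrt{|\epsilon|}\,q$ the Hamiltonian becomes $\cN+P+\varsigma\cM^2$, where $\varsigma=\operatorname{sign}\epsilon$, $\cM=\sum|z_n|^2$, $\cN=\sum(n^2+V_n)|z_n|^2$ and
\[
P=\frac\varsigma2\sum_{\substack{n_1-n_2+n_3-n_4=0\\ n_1\ne n_2,n_4}}z_{n_1}\bar z_{n_2}z_{n_3}\bar z_{n_4}-\frac\varsigma2\sum_n|z_n|^4 .
\]
Everything below commutes with $\cM$. Hence $\varsigma\cM^2$ only adds $2\varsigma\cM$ to all frequencies, and we omit it until Section \ref{sec:proof}. We write $\ad_\chi F=\{F,\chi\}=dF(X_\chi)$, where $X_\chi$ is the Hamiltonian vector field of $\chi$.

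A \emph{leg} is a pair $a=(n_a,\iota_a)\in\Lambda\times\{\pm1\}$. It stands for $z_a=z_{n_a}$ if $\iota_a=1$ and for $z_a=\bar z_{n_a}$ otherwise, and $\la a=\la{n_a}$. A monomial $z^\alpha$ is an unordered list $\alpha$ of $|\alpha|$ legs. Let $\alpha_n$ be the number of its legs at the site $n$, and $\ell_n=\ell_n(\alpha)$ the sum of their signs. Put $\Delta(\ell)=\sum n^2\ell_n$. We call $\alpha$ \emph{resonant} if $|\Delta(\ell)|\le|\alpha|^2$.

In this section a Hamiltonian is a series of monomials with $|\alpha|\ge4$ and $\sum\ell_n=\sum n\ell_n=0$. Its coefficients are holomorphic in $\{|V|_\infty<2\}$, and $|\cdot|$ denotes their supremum there. Its vector field has components $X_a=\sum_\mu X_{a\mu}z^\mu$, with $\iota_an_a=\sum_{b\in\mu}\iota_bn_b$. In particular $\la a\le\sum_{b\in\mu}\la b$. Define
\[
\Delta(a,\mu)=\sum_{b\in\mu}\iota_bn_b^2-\iota_an_a^2,\qquad
\Sigma_b(\mu)=\sum_{b'\in\mu}\la{b'}-\la b\quad(b\in\mu),
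\]
\[
v_n=\la n^{-\tau/\sigma},\qquad\|z\|_v=\sup_n|z_n|/v_n,\qquad
\hat X_{a\mu}=\big(|X_{a\mu}|\,v^\mu/v_a\big)^\sigma .
\]
Let $\varpi(a,\mu)=\max\{1,\la a\Sigma_a(\mu)^{-3}\}$ if $a\in\mu$, and $\varpi(a,\mu)=1$ otherwise. This weight records the smoothing of terms that contain the action of a very high mode.

\begin{defn}
For a homogeneous vector field $X$ set
\[
\|X\|=\sup_a\,\sup_{x\in\mathbb R}\,\sum_\mu\hat X_{a\mu}\,\varpi(a,\mu)^\sigma\,[\Delta(a,\mu)-x]^{-\sigma}.
\]
For a Hamiltonian $F$ set $\|F\|_\rho=\sum_d\rho^{d-1}\|X_F^{(d)}\|$, where $X_F^{(d)}$ is the part of $X_F$ of degree $d$.
\end{defn}

These quantities are subadditive and homogeneous of degree $\sigma$. The next two lemmas are proved in the Appendix.

\begin{lem}\label{vertex}
$\|P\|_\rho\le C\rho^2$.
\end{lem}

If $G$ has no resonant monomial, then $\{\cN,\chi\}+G=0$ is solved by
\begin{equation}\label{hom0}
\chi_\alpha=\frac{G_\alpha}{\ii(\Delta(\ell)+V\cdot\ell)},\qquad|\Delta(\ell)+V\cdot\ell|\ge\tfrac13[\Delta(\ell)].
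\end{equation}

\begin{lem}\label{lie}
Let $\chi$ be given by \eqref{hom0}.
\begin{itemize}
\item[(1)] For $k\ge1$ and $0<h\le1$, $\ \|\ad_\chi^kF/k!\|_{\rho e^{-h}}\le(C\|G\|_\rho/h)^k\|F\|_\rho$.
\item[(2)] If $F$ is resonant, then $\|\{F,\chi\}\|_\rho\le C\|G\|_\rho\sum_dd^4\rho^{d-1}\|X_F^{(d)}\|$.
\item[(3)] Let $Y=X_\chi^{(d)}$, and let $b=b(\mu)$ be a leg of $\mu$ with $\la b$ maximal. Then
\[
\sum_\mu\hat Y_{a\mu}\max\{1,\la a\Sigma_b(\mu)^{-3}\}^\sigma\le C\|X_G^{(d)}\|.
\]
\end{itemize}
\end{lem}

\subsection{The normal form}
If $\alpha$ contains both legs at the site $m$, let $\Sigma$ be the sum of $\la a$ over the legs left after removing one such pair, and put $\varpi_m(\alpha)=\max\{1,\la m\Sigma^{-3}\}$. Otherwise put $\varpi_m(\alpha)=1$.

\begin{lem}\label{bnf}
There are an absolute constant $\rho_*>0$ and a symplectic map $\Gamma$ on $\{\|z\|_v<\rho_*\}$, real analytic in $(V,z)$ and preserving $\cM$, with $\|D\Gamma-\mathrm{id}\|_{v\to v}\le\frac12$ and
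\[
(\cN+P)\circ\Gamma=\cN+R .
\]
The Hamiltonian $R$ is resonant, and for every $m$
\begin{equation}\label{cma}
\sum_\alpha c_{m\alpha}^\sigma\le C,\qquad c_{m\alpha}:=\alpha_m|R_\alpha|\,\varpi_m(\alpha)\,v^\alpha v_m^{-2}\rho_*^{|\alpha|}.
\end{equation}
If $\xi$ is small and $|z_n|\le\xi\la n^{-0.99}$ for all $n$, then
\begin{equation}\label{close}
|\Gamma(z)_n-z_n|\le C\xi^3\la n^{-1.3},\qquad|R(z)|+|P(\Gamma(z))|\le C\xi^4L^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Start from $R_0=0$, $P_0=P$ and a small $\varrho_0$. Put $e=C\varrho_0^2\ge\|P\|_{\varrho_0}$, $h_j=(j+1)^{-2}$ and $\varrho_{j+1}=\varrho_je^{-h_j}$. Let $G_j$ be the nonresonant part of $P_j$, and define $\chi_j$ by \eqref{hom0}. Its time one map sends $\cN+R_j+P_j$ to $\cN+R_{j+1}+P_{j+1}$, where $R_{j+1}=R_j+P_j-G_j$ and
\[
P_{j+1}=\{R_j,\chi_j\}+\sum_{k\ge2}\frac{\ad_{\chi_j}^kR_j}{k!}+\sum_{k\ge1}\Big(\frac{\ad_{\chi_j}^kP_j}{k!}-\frac{\ad_{\chi_j}^kG_j}{(k+1)!}\Big).
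\]
Suppose that $\|P_i\|_{\varrho_i}\le2^{-i}e$ for $i\le j$. Then
\[
\sum_dd^4\varrho_j^{d-1}\|X_{R_j}^{(d)}\|\le C\sum_{i<j}h_i^{-4}2^{-i}e\le Ce .
\]
Lemma \ref{lie}(1),(2) gives $\|P_{j+1}\|_{\varrho_{j+1}}\le C(e+h_j^{-2}2^{-j}e)2^{-j}e$. This is at most $2^{-j-1}e$ if $\varrho_0$ is small.

Let $\bar\rho=(\inf\varrho_j)^{1/\sigma}$. By Lemma \ref{lie}(3), $\|X_{\chi_j}\|_v\le C\bar\rho(2^{-j}e)^{1/\sigma}$ on the complex ball $\|z\|_v\le\bar\rho$. So the compositions of the flows converge on the ball of radius $\bar\rho/2$ to a map $\Gamma$. Cauchy's estimate bounds $D\Gamma-\mathrm{id}$ on the ball of radius $\rho_*=\bar\rho/4$. The order of vanishing of $P_j$ tends to infinity, so $(\cN+P)\circ\Gamma=\cN+R$ with $R=\lim R_j$. Since $[\Delta]\le2|\alpha|^2$ on resonant terms, \eqref{cma} follows by taking $x=0$ in the norm.

Now let $|z_n|\le2\xi\la n^{-0.99}$ and $|\mu|=d$. The largest leg $b$ of $\mu$ has $\la b\ge\la a/d$, and the next one has size at least $\Sigma_b(\mu)/d$. Hence
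\[
|z^\mu|/v^\mu\le(2\xi)^dd^2\la a^{-0.98}\Sigma_b(\mu)^{-0.98}.
\]
Also $\Sigma^{-0.98}\le\la a^{-0.32}\max\{1,\la a\Sigma^{-3}\}$. Lemma \ref{lie}(3) therefore gives $|(X_{\chi_j})_a|\le C2^{-j}\xi^3\la a^{-1.3}$, and the first bound in \eqref{close} follows. In the same way $|(X_R)_a|\le C\xi^3\la a^{-0.98}$, and $|R|\le\sum_a|z_a||(X_R)_a|$ by Euler's identity. Finally $|P(z)|\le C\|z\|_{\ell^{4/3}}^4$ by the Hausdorff--Young inequality.
\end{proof}

\section{KAM Iteration}

\subsection{Weighted norms}
Fix actions $I_n>0$ for the variables $z$, and write $z_n=\sqrt{I_n(1+y_n)}\,e^{\ii\theta_n}$. Then
\[
\{F,G\}=\sum_nI_n^{-1}(\partial_{\theta_n}F\,\partial_{y_n}G-\partial_{y_n}F\,\partial_{\theta_n}G).
\]
We expand $F=\sum_\ell F_\ell(V,y)e^{\ii\ell\cdot\theta}=\sum_{\ell,b}F_{\ell b}(V)y^be^{\ii\ell\cdot\theta}$, and put $|\ell|=\sum|\ell_n|$ and $|\ell|_*=\sum|\ell_n|\log\la n$. For a function $p(\ell)$, $pF$ denotes the series with coefficients $p(\ell)F_{\ell b}$. Note that
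\begin{equation}\label{entropy}
\sum_\ell e^{-4|\ell|_*}\le C .
\end{equation}

For $s\ge0$ let $\gamma_s=2^{-s}$. Let $Q_0\supset Q_1\supset\cdots$ be dyadic cubes in $[-1,1]^\Lambda$, where $Q_s$ has side $\gamma_s$ and center $V^s$. Let $\cU_s=\{V\in\mathbb C^\Lambda:|V-V^s|_\infty<\gamma_s\}$. Define
\[
r_{s,n}=\tfrac1{20}\min\{1,\gamma_s\la n^\kappa\},\qquad W_{s,n}=\max\{1,\gamma_s\la n^\kappa\}.
\]
Let $\vartheta_s(\ell,b)$ be the largest of the following numbers: $1$; $W_{s,n}^{1/2}$ for $\ell_n\ne0$; and $W_{s,n}$ for $\ell_n=0\ne b_n$. Checking site by site, we see that $\vartheta_s$ is submultiplicative in $(\ell,b)$ and nondecreasing in $b$. For $\rho\in[1,2]$ put
\[
F^s_{\ell b}=\sup_{\cU_s}|F_{\ell b}|\;r_s^b\,e^{\rho(|\ell|+|b|)}\,\vartheta_s(\ell,b).
\]

\begin{defn}
A \emph{weight} is a summable family $w_\ell\ge0$, $\ell\in\Z^\Lambda$. With the convention $0/0=0$, set
\begin{align*}
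\cA_s^\rho(F;w)&=\sup_m\frac1{I_m}\sum_{\ell,b}\Big(\frac{b_m}{r_{s,m}}+|\ell_m|\Big)\frac{F^s_{\ell b}}{w_\ell},\\
\cB_s^\rho(F;w)&=\sum_m\frac1{I_m\la m^\kappa W_{s,m}^{1/2}}\sum_{\ell,b}|\ell_m|\frac{F^s_{\ell b}}{w_\ell},\\
\|F\|_{s,w}^\rho&=\cA_s^\rho(F;w)+\gamma_s^{-1}\cB_s^\rho(F;w).
\end{align*}
\end{defn}

The quantity $\cA_s$ measures the vector field. The quantity $\gamma_s^{-1}\cB_s$ is the price of working on a thin domain in the actions.

\begin{lem}\label{norms}
\begin{itemize}
\item[(1)] $\displaystyle\sup_m\frac1{I_mr_{s,m}}\sum_{\ell,b}(b_m+|\ell_m|)\frac{F^s_{\ell b}}{w_\ell}\le C\|F\|^\rho_{s,w}$.
\item[(2)] $\cA_s^\rho$ and $\cB_s^\rho$ are nonincreasing in $s$. If $F$ has only terms with $\ell=0$ and $|b|\ge2$, then $\cA_s^\rho(F;w)\le(\gamma_s/\gamma_j)\cA_j^\rho(F;w)$ for $j\le s$.
\item[(3)] With $*$ denoting convolution of weights,
\[
\|\ad_\chi^kF/k!\|^{\rho-h}_{s,w^{*(k+1)}}\le(C\|\chi\|^\rho_{s,w}/h)^k\|F\|^\rho_{s,w}.
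\]
\end{itemize}
\end{lem}

\begin{proof}
Part (1) follows from $r_{s,m}^{-1}\le20(1+\gamma_s^{-1}\la m^{-\kappa}W_{s,m}^{-1/2})$.

(2) The radii, the sets $\cU_s$ and the numbers $\vartheta_s$ decrease with $s$, which settles $\cA_s$. For $\cB_s$ we need $\vartheta_sW_{s,m}^{-1/2}\le\vartheta_jW_{j,m}^{-1/2}$ when $\ell_m\ne0$. If $\vartheta_s=1$, this holds because $\vartheta_j\ge W_{j,m}^{1/2}$. Otherwise $\vartheta_s/\vartheta_j\le(\gamma_s/\gamma_j)^{1/2}\le(W_{s,m}/W_{j,m})^{1/2}$.

For the last claim, take $n\in\operatorname{supp}b$ with $|n|$ maximal, and $k\in\operatorname{supp}(b-e_m)$. Then $r_{s,k}/r_{j,k}\le r_{s,n}/r_{j,n}$, and $r_{s,n}W_{s,n}=(\gamma_s/\gamma_j)r_{j,n}W_{j,n}$.

(3) Terms $(\ell,b)$ of $F$ and $(\ell',b')$ of $G$ contribute to $\{F,G\}$ terms of total size at most
\[
F^s_{\ell b}\,G^s_{\ell'b'}\sum_k\frac{(b_k+|\ell_k|)(b'_k+|\ell'_k|)}{I_kr_{s,k}} .
\]
The factors $b_m$ and $|\ell_m|$ in the norm are subadditive, and $(w*w')_{\ell+\ell'}\ge w_\ell w'_{\ell'}$. Let $\mathsf d$ multiply each term by $|\ell|+|b|$. By (1),
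\[
\|\{F,G\}\|_{s,w*w'}\le C\|\mathsf dF\|_{s,w}\|G\|_{s,w'}+C\|F\|_{s,w}\|\mathsf dG\|_{s,w'}.
\]
Apply this $k$ times, lowering $\rho$ by $h/k$ each time, and use $k^k\le e^kk!$.
\end{proof}

\subsection{The homological equation}
At step $s$ we have $H_s=Z_s+P_s$, where $Z_s$ is the average of $H_s$ in $\theta$, and $H_0=\cN+R$. Put
\[
\omega_{s,m}=I_m^{-1}\partial_{y_m}Z_s,\qquad\zeta_{s,\ell}=\frac{\omega_s\cdot\ell}{\gamma_s|\ell|}\quad(\ell\ne0).
\]
These are functions of $(V,y)$. Define
\begin{equation}\label{chi}
P_s^\flat=\sum_{\ell\ne0}e^{-\zeta_{s,\ell}^2}P_{s,\ell}\,e^{\ii\ell\cdot\theta},\qquad
\chi_s=\sum_{\ell\ne0}\frac{1-e^{-\zeta_{s,\ell}^2}}{\ii\,\omega_s\cdot\ell}P_{s,\ell}\,e^{\ii\ell\cdot\theta}.
\end{equation}
Then $\{Z_s,\chi_s\}+P_s=P_s^\flat$. If $\Phi_s$ is the time one map of $\chi_s$, we get $H_{s+1}:=H_s\circ\Phi_s=Z_s+P_s^\flat+E_{s+1}$, with
\begin{equation}\label{new}
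E_{s+1}=\sum_{k\ge1}\Big(\frac{\ad_{\chi_s}^kP_s}{k!}+\frac{\ad_{\chi_s}^k(P_s^\flat-P_s)}{(k+1)!}\Big).
\end{equation}
Setting $E_0=R$, we obtain by induction
\begin{equation}\label{decomp}
Z_s=\cN+\sum_{j\le s}(E_j)_0,\qquad P_s=\sum_{j\le s}\Psi_{j,s}E_j,
\end{equation}
where $(E_j)_0$ is the average of $E_j$ and
\[
\Psi_{j,s}F=\sum_{\ell\ne0}\exp\Big(-\sum_{j\le i<s}\zeta_{i,\ell}^2\Big)F_\ell\,e^{\ii\ell\cdot\theta}.
\]
For $\ell\ne0$ define $\pi_{s,s}(\ell)=|\ell|^{-1}$ and
\[
\pi_{j,s}(\ell)=|\ell|^{-1}\exp\big(-\tfrac18\zeta_{s-1,\ell}(V^s,0)^2\big)\quad(j<s).
\]
Put $\pi_{j,s}(0)=0$.

\begin{lem}\label{mult}
Suppose that for all $i\le s$
\begin{equation}\label{Z}
\sup_{V\in\cU_s}|\omega_i(V,0)-\omega_i(V^s,0)|_\infty\le2\gamma_s,\qquad
\sup_m\frac1{I_mr_{s,m}}\sum_{|b|\ge2}b_m|b|\,(Z_i)^s_{0b}\le\gamma_s .
\end{equation}
Then, for every weight $w$ and with the same $\rho$ as in \eqref{Z},
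\[
\|\Psi_{j,s}F\|^\rho_{s,w}\le C\big\||\ell|^2\pi_{j,s}^2F\big\|^\rho_{s,w},\qquad
\|P_s^\flat\|^\rho_{s,w}+\gamma_s\|\chi_s\|^\rho_{s,w}\le C\|P_s\|^\rho_{s,w}.
\]
\end{lem}

The proof is in the Appendix.

\subsection{The initial weight}
Write $I_n=|\epsilon|g_n^2\la n^{-2}$. We assume that the $g_n>0$ are independent random variables with
\begin{equation}\label{g}
\E\big(e^{g_n}+g_n^{-3/2}\big)\le C .
\end{equation}
Constant sequences with values in $[1/2,2]$ are allowed. The next lemma is also proved in the Appendix.

\begin{lem}\label{initial}
Let $G_n=(\la n/|\epsilon|)^\tau$. There is a weight $w^0$, depending measurably on $I$, such that the following holds with probability at least $1-C\beta^\tau$. For all $n$ we have $G_n^{-1}\la n^{-1}\le g_n\le G_n$, and for every cube $Q_0$
\[
\|R\|^2_{0,w^0}\le1,\qquad\sum_\ell w^0_\ell(1+|\ell|_*)^{30}\le\beta^{1/100}.
\]
\end{lem}

Actions with these properties are called \emph{admissible}.

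\section{Iteration and Convergence}

Fix admissible actions $I$. The parameters of the iteration are:
\begin{itemize}
\item[] $\eta=\beta^{1/100}$, the size of the initial weight;
\item[] $\rho_s=1+\frac1{s+1}$ and $\rho_s'=\frac12(\rho_s+\rho_{s+1})$, the widths of analyticity;
\item[] $K_s=\eta^{-1/5}(s+1)^3$, the loss allowed in Markov's inequality;
\item[] $e_s=\eta^{3/5}(s+1)^{-18}$, the size of the $s$-th transformation.
\end{itemize}

\subsection{The iterative lemma}
The hypothesis at step $s$ is that for each $j\le s$ there is a weight $w^j$, determined by $I$ and $Q_j$, such that
\begin{equation}\label{ind}
\|E_j\|^{\rho_j}_{j,w^j}\le1,\qquad\sum_\ell w^j_\ell(1+j+|\ell|_*)^{30}\le\eta\gamma_j .
\end{equation}
For $s=0$ this is Lemma \ref{initial}. Every $Q_0$ is called \emph{good}. A cube $Q_s$ is good if $Q_{s-1}$ is good and, for all $j<s$,
\begin{equation}\label{good}
\cB_j^{\rho_j}(\pi_{j,s}E_j;w^j)\le K_s\gamma_s,\qquad
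\sum_\ell\pi_{j,s}(\ell)\,w^j_\ell(1+s+|\ell|_*)^{30}\le K_s\eta\gamma_s .
\end{equation}
For $j=s$ these bounds follow from \eqref{ind}.

\begin{lem}\label{iter}
Assume \eqref{ind} for $j\le s$, and let $Q_s$ be good. Then there is a weight $\hat w$ with
\begin{equation}\label{what}
\|P_s\|^{\rho_s'}_{s,\hat w}\le\gamma_s,\quad\|P_s^\flat\|^{\rho_s'}_{s,\hat w}\le\gamma_s,\quad\|\chi_s\|^{\rho_s'}_{s,\hat w}\le1,\quad\sum_\ell\hat w_\ell\le Ce_s .
\end{equation}
Moreover \eqref{ind} holds for $j=s+1$ on every $Q_{s+1}\subset Q_s$.
\end{lem}

\begin{proof}
By \eqref{ind}, $w^j_0\le\eta\gamma_j(j+1)^{-30}$. So the contribution of $(E_j)_0$ to the frequencies at $y=0$ is bounded on $\cU_j$ by
\begin{equation}\label{shift}
\eta\gamma_j(j+1)^{-30}.
\end{equation}
For $j<s$, the polydisc $\cU_s$ lies within distance $\frac34\gamma_j$ of $V^j$. Cauchy's estimate gives the first bound in \eqref{Z}. By Lemma \ref{norms}(2), the left side of the second bound, with $\rho=\rho_s'$, is at most
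\[
\sum_{j\le s}C(j+1)^2\frac{\gamma_s}{\gamma_j}\,\eta\gamma_j(j+1)^{-30}\le\gamma_s .
\]
Thus Lemma \ref{mult} applies. We use one factor $\pi_{j,s}$ to reduce the weight, and absorb $|\ell|^2$ by passing from $\rho_j$ to $\rho_s'$. By Lemma \ref{norms}(2) and \eqref{good},
\[
\|\Psi_{j,s}E_j\|^{\rho_s'}_{s,\pi_{j,s}w^j}\le C(s+1)^4\Big(\cA_j^{\rho_j}(E_j;w^j)+\gamma_s^{-1}\cB_j^{\rho_j}(\pi_{j,s}E_j;w^j)\Big)\le C(s+1)^4K_s .
\]
Take $\hat w=C(s+1)^5K_s\gamma_s^{-1}\sum_{j\le s}\pi_{j,s}w^j$ with $C$ large. The first three bounds in \eqref{what} follow from \eqref{decomp} and Lemma \ref{mult}. By \eqref{good},
\[
\sum_\ell\hat w_\ell(1+s+|\ell|_*)^{30}\le x_s:=C\eta^{3/5}(s+1)^{12},
\]
which implies the fourth bound.

Passing from $s$ to $s+1$ at most doubles the norm. Hence \eqref{new} and Lemma \ref{norms}(3) give the first part of \eqref{ind} for
\[
w^{s+1}=\gamma_s\sum_{k\ge1}\big(C(s+1)^2\big)^k\,\hat w^{*(k+1)}.
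\]
Since $|\cdot|_*$ is subadditive, the moment of $\hat w^{*(k+1)}$ in \eqref{ind} is at most $C(k+1)^{30}x_s(Ce_s)^k$. Therefore
\[
\sum_\ell w^{s+1}_\ell(2+s+|\ell|_*)^{30}\le C\gamma_s(s+1)^2x_se_s\le C\eta^{6/5}\gamma_s\le\eta\gamma_{s+1}.\qedhere
\]
\end{proof}

By \eqref{what} and Lemma \ref{norms}(1), the flow of $\chi_s$ satisfies
\begin{equation}\label{disp}
|\dot y_n|\le Ce_sr_{s,n},\qquad|\dot\theta_n|\le Ce_s .
\end{equation}
So it is defined up to time one on $\{|y_n|<r_{s,n}e^{\rho_{s+1}}\}$, stays in $\{|y_n|<r_{s,n}e^{\rho_s'}\}$, and is represented there by its Lie series.

\begin{rem}\label{global}
Written in the variables $(V,|z|^2,\theta)$, the formulas \eqref{chi} involve neither $I$ nor $Q_s$. These enter only the estimates. By induction and uniqueness for ordinary differential equations, the functions $H_s$ and $\chi_s$ built from different admissible $I$ and good cubes agree wherever their real domains overlap. So, for each $V$, the map $\Phi_s$ is the time one map of a single Hamiltonian vector field on the union of these domains. In particular it is injective and preserves volume and $\cM$.
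\end{rem}

\subsection{The measure of the good cubes}

\begin{lem}\label{measure}
Outside a set of $V$ of measure $C\eta^{1/10}$, all the cubes containing $V$ are good, and $\omega=\lim\omega_s(V,0)+2\varsigma\sum I_n$ satisfies
\begin{equation}\label{dioph}
|\omega\cdot\ell|\ge\eta\,e^{-4|\ell|_*}\qquad(\ell\ne0).
\end{equation}
\end{lem}

\begin{proof}
On the union of the good cubes of level $i$, the map $V\mapsto\omega_i(V,0)-V$ has Lipschitz constant $C\eta$ for $|\cdot|_\infty$. Indeed, for the contribution of $(E_j)_0$ we use Cauchy's estimate and Remark \ref{global} if $|V-V'|_\infty\le\gamma_j/4$, and \eqref{shift} otherwise.

Hence, between good points on a line with direction $(\operatorname{sign}\ell_n)_n$, the function $\omega_i\cdot\ell$ increases at rate at least $|\ell|/2$. A cube is swept out by such lines issuing from at most $|\ell|$ faces. So for $j\le i$ and any constant $a$,
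\begin{equation}\label{slab}
\PP\big(Q_i\text{ is good},\ |\omega_i(V,0)\cdot\ell-a|\le x\ \big|\ Q_j\big)\le4x/\gamma_j .
\end{equation}
The same holds for the limit frequency. With \eqref{entropy}, this shows that \eqref{dioph} removes a set of measure $C\eta$.

For $V\in Q_s$ we have $|\zeta_{s-1,\ell}(V,0)-\zeta_{s-1,\ell}(V^s,0)|\le1$. Let $\E'$ denote expectation on the event that $Q_{s-1}$ is good, conditional on $Q_j$. By \eqref{slab}, for $j<s$,
\[
\E'\pi_{j,s}(\ell)\le C\gamma_s/\gamma_j,\qquad\E'\pi_{j,s}(\ell)^{1/2}\le C|\ell|^{1/2}\gamma_s/\gamma_j .
\]
The weight $w^j$ and the sizes $(E_j)^j_{\ell b}$ are determined by $Q_j$. By \eqref{ind} and Markov's inequality, the first bound in \eqref{good} fails with probability at most $C/K_s$.

For the second bound we split the sum. If $j\ge s/2$ or $|\ell|_*>s/50$, then $1+s+|\ell|_*\le51(1+j+|\ell|_*)$. These terms exceed $\frac12K_s\eta\gamma_s$ with probability at most $C/K_s$. There remain the terms with $j<s/2$ and $|\ell|_*\le s/50$. By \eqref{entropy} there are at most $C2^{s/8}$ of them, and each has $w^j_\ell\le\eta\gamma_j$. Apply Markov's inequality to the square root of their sum, and use subadditivity of the square root. They exceed $\frac12K_s\eta\gamma_s$ with probability at most
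\[
C2^{s/8}s^{16}K_s^{-1/2}(\gamma_s/\gamma_j)^{1/2}\le C\eta^{1/10}s^{16}2^{-s/8}.
\]
Summing over $j<s$ and over $s$ finishes the proof.
\end{proof}

\subsection{Convergence}
Let $V$ be as in Lemma \ref{measure}, and put $\Phi^s=\Phi_0\circ\dots\circ\Phi_{s-1}$. On vectors $(y,\theta)$ consider the norms
\[
|(y,\theta)|_s=\max_n\,W_{s,n}^{-1/2}\max\{|y_n|/r_{s,n},|\theta_n|\},
\]
which increase with $s$. Differentiating a term $(\ell,b)$ along a unit vector for $|\cdot|_s$ costs at most $(|\ell|+|b|)\vartheta_s(\ell,b)$. The factor $\vartheta_s$ is part of the norm, so by \eqref{what} the map $\Phi_s$ has Lipschitz constant $1+C(s+1)^2e_s$ for $|\cdot|_s$. Thus $\Phi^s$ is $2$-Lipschitz from $|\cdot|_s$ to $|\cdot|_0$. By \eqref{disp}, $|\Phi^{s+1}-\Phi^s|_0\le Ce_s$. Consequently $\Phi^s(0,\cdot)$ converges uniformly to a map $\tilde U$, which in the variables $z$ has the form
\begin{equation}\label{tU}
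\tilde U_n(\theta)=\sqrt{I_n(1+y_n(\theta))}\,e^{\ii(\theta_n+\varphi_n(\theta))},\qquad|y_n|,|\varphi_n|\le\eta^{1/2}.
\end{equation}
We record three properties.

\emph{Equicontinuity.} For fixed $s$, $W_{s,n}\to\infty$ as $|n|\to\infty$. So each $\tilde U_n$ has a modulus of continuity for the product topology which is independent of $D$, $V$ and $I$.

\emph{Invariance.} On $y=0$, the vector field of $H_s$ differs from $(0,\omega_s)$ by at most $C\gamma_se_s$ in $|\cdot|_s$. In the limit, $\tilde U(\theta+t\lim\omega_s)$ is an orbit of $\cN+R$.

\emph{Energy.} We have $\{H_s,\chi_s\}=P_s^\flat-P_s+\{P_s,\chi_s\}$. By Lemma \ref{norms}(1), summed over $m$, this is at most $Ce_s\sum I_m$. Hence
\begin{equation}\label{energy}
|H_0\circ\Phi^s-H_0|\le\eta^{1/2}\sum_mI_m\qquad\text{on }y=0 .
\end{equation}

Admissible actions satisfy $2\sqrt{I_n}\le\xi\la n^{-0.999}$ with $\xi=2|\epsilon|^{0.499}$, so Lemma \ref{bnf} applies on these tori. Put $U=|\epsilon|^{-1/2}\Gamma\circ\tilde U$. It commutes with the phase rotations, and $\cM=\sum I_n$ on it. So it parametrizes an invariant torus of the truncation of \eqref{nls}, with the frequency $\omega$ of Lemma \ref{measure}. By \eqref{close}, \eqref{shift} and \eqref{tU}, it obeys the two estimates of Definition \ref{torus}, with actions $I_n/|\epsilon|$ and error $C\beta^{1/200}$.

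\subsection{Proof of Theorem \ref{main}}\label{sec:proof}
\emph{Step 1: the measure of the truncated tori.} Let $\mathbf P$ be the joint law $dV\,d\PP_{V,L}$, and let $z=\sqrt{|\epsilon|}(q_n)_{n\in\Lambda}$. Compare $\mathbf P$ with the product of $dV$ and the Gaussian measure with variances $(n^2-1+L^2)^{-1}$. The relative density is at most
\[
\prod_n\Big(1+\frac2{n^2-1+L^2}\Big)\le C .
\]
Under the product measure, $g_n=\la n|q_n|$ satisfies \eqref{g}. By Lemmas \ref{initial} and \ref{measure}, there is a compact set $\mathcal C$ of pairs $(V,z)$, of probability at least $1-C\beta^\tau$, on which $I=(|z_n|^2)_n$ is admissible and $V$ is as in Lemma \ref{measure}.

On $\mathcal C$ the continuous maps $\Xi_s=\Gamma\circ\Phi^s$ converge uniformly to a map $\Xi$. By Remark \ref{global}, for fixed $V$ each $\Xi_s$ is injective and preserves volume and $\cM$. The law of $z$ has density proportional to $\exp(-(\cN+L^2\cM)/|\epsilon|)$. Moreover
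\[
\cN\circ\Xi_s-\cN=(H_0\circ\Phi^s-H_0)+R-P\circ\Xi_s .
\]
By \eqref{close} and \eqref{energy}, on $\mathcal C$,
\[
|\epsilon|^{-1}|\cN\circ\Xi_s-\cN|\le C\beta^{1/200}|\epsilon|^{-2\tau}L^{-1/2}+C|\epsilon|^{0.99}L^{-1/2}\le C\beta^\tau .
\]
Hence $\{(V,\Xi_s(z)):(V,z)\in\mathcal C\}$ has probability at least $1-C\beta^\tau$. For large $s$ this set lies in any given neighborhood of the compact set $\cK^D=\{(V,\Xi(z)):(V,z)\in\mathcal C\}$. Therefore $\cK^D$ has probability at least $1-C\beta^\tau$.

Regard $\cK^D$ as a cylinder set of pairs $(V,u)$, and put $\cK=\limsup_{D\to\infty}\cK^D$. Then $\mathbf P(\cK)\ge1-C\beta^\tau$.

\emph{Step 2: removing the truncation.} Let $(V,u)\in\cK$. For infinitely many $D$, the truncation of $u$ equals $U^D(\theta^D)$, for a torus with actions $I^D$ and frequency $\omega^D$. Extend $U^D$ and $\tilde U^D$ to $\T^{\Z}$ by ignoring the extra angles and setting the extra modes to zero.

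Their coefficients are $O(\la n^{-0.999})$, uniformly in $D$. By the equicontinuity above and the Lipschitz bound on $\Gamma$, both families are equicontinuous with values in $H^{2/5}$. Along a subsequence, $U^D\to U$ and $\tilde U^D\to\tilde U$ uniformly, and $I^D,\omega^D,\theta^D$ converge coordinatewise. The limit actions are positive, by the lower bound on $g_n$. The limit frequencies satisfy \eqref{dioph}. The estimates of Definition \ref{torus} persist, and $u$ lies in the image of $U$. Since $H^{2/5}\subset L^6$, we can pass to the limit in Duhamel's formula. So $U(\theta+\omega t)$ solves \eqref{nls}.

It remains to prove that $U$ is injective. Suppose that $U(\theta)=U(\theta+\phi)$. Uniqueness for \eqref{nls} and density of the line $\omega t$ in $\T^{\Z}$ give $U(\cdot+\phi)=U$. Since $\|z-z'\|_v\le2\|\Gamma(z)-\Gamma(z')\|_v$ uniformly in $D$, also $\tilde U(\cdot+\phi)=\tilde U$. By \eqref{tU}, $\int\tilde U_n(\theta)e^{-\ii\theta_n}d\theta\ne0$. Hence $\phi_n=0$ for every $n$. This proves part (2), with $c=10^{-4}$.

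For part (1), take the $g_n$ to be the given constants. The event in Lemma \ref{initial} has positive probability, so it is certain. Take the upper limit as $D\to\infty$ of the sets of $V$ given by Lemma \ref{measure}, and repeat Step 2. \qed

\subsection{Proof of Theorem \ref{gibbs}}
Apply Theorem \ref{main} with $L=2^k$. The numbers $\delta$ are summable in $k$. By the Borel--Cantelli lemma, for almost every $V$ and all large $k$, there is a torus with $I_n=\la n^{-2}$, and $\PP_{V,L}(\cK_V)\ge3/4$. The first fact proves (1).

The mean mass under $\PP_{V,L}$ is $O(1/L)$. So for large $k$, the part $\cK'$ of $\cK_V$ where the mass is at most $B$ has $\PP_{V,L}(\cK')\ge1/2$. (Take $B=1$ if $\epsilon>0$.) On $\cK'$ the measures $\PP_{V,L}$ and $\mathsf G_V$ are equivalent, which proves (2). For $\epsilon>0$, Jensen's inequality gives $\mathsf G_V\le C\,\PP_{V,4}$. The last assertion of the theorem is therefore Theorem \ref{main}(2) with $L=4$.

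For (3), consider the invariant functions $A_n=\limsup_{T\to\infty}T^{-1}\int_0^T|q_n(t)|\,dt$. By Definition \ref{torus}(2),
\[
\big|A_n-|q_n|\big|\le C\delta\big(|q_n|+\la n^{-1}\big)\qquad\text{on }\cK'.
\]
Let $J$ be the pair (mass, momentum), and suppose that $A_n=f_n(J)$ almost everywhere for every $n$.

Under $\PP_{V,L}$, the modes $0$ and $1$ contribute to $J$ an independent summand with a density on $\mathbb R^2$. The contribution of the mode $n$ tends to zero in probability as $n\to\infty$. Translations are continuous in $L^1(\mathbb R^2)$. Hence the law of $(J,\la n|q_n|)$ approaches the product of its marginals in total variation. For every constant $a$, the probability that $\big||q_n|-a\big|\le C\delta(|q_n|+\la n^{-1})$ is at most $C'\delta$. Letting $n\to\infty$, we get $1/2\le C'\delta$. This is false for large $k$. \qed

\section{Appendix}

\subsection{Technical lemmas}
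The first lemma is a standard divisor bound; compare \cite{DNY}.

\begin{lem}\label{div}
Let $m\ne0$ and $M\ge1$. A square of side $M$ contains at most $CM^{\tau/2}$ integer points $(j,l)$ with $jl=m$.
\end{lem}

\begin{proof}
If $|m|\le M^6$, use the classical bound on the number of divisors. Otherwise, three distinct divisors of modulus at least $|m|^{1/2}$ in an interval of length $M$ would have least common multiple at least $|m|^{3/2}M^{-3}>|m|$. This is impossible, so there are at most four points.
\end{proof}

For $\ell\ne0$ let $N(\ell)=\max\{\la n:\ell_n\ne0\}$, and write $T^{|\ell|}=\prod_nT_n^{|\ell_n|}$.

\begin{lem}\label{count}
Let $0\le T_n\le\nu_*\la n^{-0.998}$ with $\nu_*\le1/8$. Summing over the $\ell\ne0$ with $\sum\ell_n=\sum n\ell_n=0$ and $N\le N(\ell)<2N$, we have
\[
\sum_\ell(2T)^{|\ell|}e^{-\sqrt{|\Delta(\ell)|}}\le C\nu_*^3N^{-2.49}\exp\Big(C\sum_{\la n<2N}T_n\Big).
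\]
\end{lem}

\begin{proof}
List the $d=|\ell|\ge4$ legs of $\ell$ so that $|n_1|\ge|n_2|\ge\cdots$. No two have the same site and opposite signs. Conservation of momentum gives $\la{n_2}\ge N/d$. We claim that
\[
N\le\la{n_1}\le|\Delta|+d\la{n_3}^2 .
\]
If the first two legs have opposite signs and $n_1=-n_2$, this follows from conservation of momentum. In all other cases $|\iota_1n_1^2+\iota_2n_2^2|\ge|n_1|$, and the claim follows from the definition of $\Delta$. Hence
\[
T_{n_1}T_{n_2}T_{n_3}\le\nu_*^3d^{3/2}[\Delta]^{1/2}N^{-2.495}.
\]

Fix $\Delta$, the first three signs and the other legs. Then $S_1=\sum_{i\le3}\iota_in_i$ and $S_2=\sum_{i\le3}\iota_in_i^2$ are known. Up to reordering and a global sign, there are two cases. For the signs $(+,-,+)$,
\[
S_1^2-S_2=2(n_2-n_1)(n_2-n_3)\ne0 .
\]
For the signs $(+,+,+)$, $3S_2-S_1^2=2(x^2+xy+y^2)$ with $x=n_1-n_2$ and $y=n_2-n_3$. By the divisor bound in $\Z$ and in the Eisenstein integers, there are at most $CN^{0.005}$ triples.

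Finally, the sum over $\Delta$ converges. Since $d^{3/2}\le C2^d$, the sum over the other legs is at most $C\prod_{\la n<2N}(1-4T_n)^{-2}$.
\end{proof}

\subsection{Proof of Lemma \ref{vertex}}
The term $|z_n|^2z_n$ has $\varpi=1$ and contributes $O(1)$. The other terms of the $n$-th component are $z_{n_1}\bar z_{n_2}z_{n_3}$, with $n_1=n+j$, $n_3=n+l$, $n_2=n+j+l$ and $jl\ne0$. They have $\varpi=1$ and $\Delta=-2jl$. With $N=\la n$, we must show that, uniformly in $x$,
\[
\sum_{j,l\ne0}\big(\la{n_1}\la{n_2}\la{n_3}\big)^{-\tau}[2jl-x]^{-\sigma}\le CN^{-\tau}.
\]
Let $M_1\ge M_2\ge M_3$ be the dyadic sizes of the $\la{n_i}$. Then $M_1\gtrsim N$, and $M_2\gtrsim M_1$ unless $M_1\lesssim N$.

Let $k$ be the $n_i$ of smallest modulus, and put $h=k-n$. For fixed $k$, the point $(j,l)$ lies on one of the lines $j=h$, $l=h$, $j+l=h$. On such a line, $2jl-x$ is a polynomial of degree one or two in an integer variable. Call a point \emph{near} if this variable is within distance one of the real part of a root, and \emph{far} otherwise.

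\textbf{Near points.} For fixed $M_1,M_2,M_3$ there are $O(M_3)$ near points. They lie in $O(1)$ squares of side $O(M_2)$. By Lemma \ref{div}, the sum of $[2jl-x]^{-\sigma}$ over them is $O(M_2^{\tau/2}M_3^\tau)$. Their total contribution is thus at most $C\sum_{M_1,M_2,M_3}M_1^{-\tau}M_2^{-\tau/2}\le CN^{-\tau}$.

\textbf{Far points.} Fix $M_1$ and $k$, and let $F(k)$ be the sum of $[2jl-x]^{-\sigma}$ over the far points. Comparison with an integral gives
\[
F(k)\le CM_1^\tau[h]^{-\sigma}+C[h^2-2x]^{\tau-1/2},
\]
where the two terms come from the linear and the quadratic case. Let $h_0=\sqrt{\max\{2x,0\}}$. Apart from $O(1)$ values of $h$, we have $[h^2-2x]\gtrsim[|h|-h_0][h]$. Also $|h|\gtrsim N$ when $M_3\ll N$. Summing directly when $M_3\ll N$, and by the Cauchy--Schwarz inequality otherwise, we get
\[
\sum_{\la k\sim M_3}F(k)\le C(M_1M_3)^\tau\min\{1,M_3/N\}^{1/2}+C .
\]
The relations between the $M_i$ show that $(M_1M_2M_3)^{-\tau}\le CM_1^{-2\tau}M_3^{-\tau}(1+N/M_3)^\tau$. The sum over $M_3\le M_1$ is therefore at most
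\[
CM_1^{-\tau}\log(2+M_1/N)+CM_1^{-2\tau}N^\tau .
\]
Summing over dyadic $M_1\gtrsim N$ gives $CN^{-\tau}$. \qed

\subsection{Proof of Lemma \ref{lie}}
\textbf{Step 1: a very high leg.} Let $b\ne a$ be legs with $\iota_bn_b=\iota_an_a+j$, where $|j|\le S$, $S\ge2L$ and $S^3<\la a$. Then
\begin{equation}\label{high}
|\iota_bn_b^2-\iota_an_a^2|\ge\tfrac12[j]\la a+S^2 .
\end{equation}
Indeed, $S^2\le\la a/8$. If the signs are equal, then $j\ne0$ and the left side is at least $1.9|j|\la a$. If they are opposite, it is at least $n_a^2\ge0.9\la a^2$.

Next let $X$ be homogeneous. Consider the $\mu$ that contain a leg $b$ with $\Sigma_b(\mu)^3<\la a$, and define $j$ as above. For fixed $\iota_b$, $j$ and $\Sigma_b(\mu)\sim S$, the number $\Delta(a,\mu)$ lies in an interval of length $O(S^2)$. Also $|j|\lesssim S$. Summing over these $\mu$, with $S$ dyadic,
\begin{equation}\label{window}
\sum_\mu\hat X_{a\mu}\big([j]\Sigma_b(\mu)^3\big)^{-\sigma}\le C\|X\|\sum_SS^{2\sigma}S^{-3\sigma}S^\tau\le C\|X\| .
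\end{equation}
Part (3) follows. If the maximum there equals $1$, or if $b=a$, use \eqref{hom0} and the definition of the norm with $x=0$. Otherwise $|\Delta|\ge\frac12[j]\la a$ by \eqref{high}, and we apply \eqref{window} to $X_G^{(d)}$.

\textbf{Step 2: one substitution.} Choose an order for the legs of each monomial, so that monomials become words. The norm extends to fields made of words, and it does not increase when we forget the order. Let $X\circ_iX'$ be obtained by replacing the $i$-th letter $z_b$ of each word of $X$ by $X'_b$. Then $DX\cdot X'=\sum_iX\circ_iX'$.

Let $X$ be homogeneous, and let $Y=X_\chi^{(d')}$ and $Y'=X_G^{(d')}$. We claim that
\begin{equation}\label{subst}
\|X\circ_iY\|+\|Y\circ_iX\|\le C\|X\|\,\|Y'\| .
\end{equation}
Let $(a,\mu)$ be the outer term and $(b,\mu')$ the inner term, with frequencies $\Delta_1$ and $\Delta_2$. The composite term has frequency $\Delta_1+\Delta_2$, and the factors $v^\mu/v_a$ multiply. Let $\varpi$ be the weight of the composite term.

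\emph{Case 1: $\varpi\le\varpi(a,\mu)$.} If $Y$ is outer, sum first over $\mu'$ with the shift $x-\Delta_1$, and then over $\mu$ using the divisor $[\Delta_1]$. If $Y$ is inner, do the same after applying
\[
[\Delta_2]^{-\sigma}[\Delta_1+\Delta_2-x]^{-\sigma}\le[\Delta_1-x]^{-\sigma}\big([\Delta_2]^{-\sigma}+[\Delta_1+\Delta_2-x]^{-\sigma}\big).
\]

\emph{Case 2: $\varpi>\varpi(a,\mu)$.} Then the composite word contains $a$, and $\varpi=\la a\Sigma^{-3}>1$, where $\Sigma$ is the sum of the sizes of its other legs. Since $\la b\le\sum_{b'\in\mu'}\la{b'}$, this is only possible if $a\in\mu'$ and $b\ne a$. Then $\Sigma=\Sigma_b(\mu)+\Sigma_a(\mu')$. By \eqref{high} with $S=\Sigma$, both $|\Delta_1|$ and $|\Delta_2|$ are at least $\frac12[j]\la a$. So $\varpi$ divided by the divisor of $Y$ is at most $C([j]\Sigma_b(\mu)^3)^{-1}$. Sum over $\mu'$ with the shift $x-\Delta_1$, and then over $\mu$ by \eqref{window}. This proves \eqref{subst}.

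\textbf{Step 3: proof of (2).} We have $X_{\{F,\chi\}}=DX_F\cdot X_\chi-DX_\chi\cdot X_F$. Let $X=X_F^{(d)}$. By \eqref{subst}, $\|DX\cdot Y\|\le Cd\|X\|\|Y'\|$.

In $Y\circ_iX$ the inner term is resonant, so $|\Delta_2|\le(d+1)^2$. Case 2 cannot occur, since there $(d+1)^2\le\Sigma^2<\frac12\la a\le|\Delta_2|$. In Case 1 we have $|\Delta_1|>(d')^2$, and so
\[
[\Delta_1]^{-\sigma}[\Delta_1+\Delta_2-x]^{-\sigma}\le C(d')^{-2\sigma}d^4[\Delta_2]^{-\sigma}[\Delta_1-x]^{-\sigma}.
\]
The factor $(d')^{-2\sigma}$ pays for the sum over $i\le d'$.

\textbf{Step 4: proof of (1).} The field of $\ad_\chi^kF$ is a signed sum over planar rooted trees. One vertex carries a homogeneous part of $X_F$, and $k$ vertices carry homogeneous parts of $X_\chi$. A given tree occurs at most $k!$ times, because an occurrence is determined by the order in which the $k$ vertices were added. Thus its coefficient in $\ad_\chi^kF/k!$ has modulus at most one.

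Each tree can be built from its $X_F$ vertex by $k$ substitutions as in \eqref{subst}: first add the ancestors of that vertex, and then the remaining vertices. So its norm is at most $C^k$ times the product of the norms of the corresponding parts of $X_F$ and $X_G$.

Fix the degrees $d_0,\dots,d_k$ of the vertices in depth-first order, and the position of the $X_F$ vertex. The tree is then determined by which $k$ of the $\sum d_i$ slots are occupied. So there are at most
\[
\binom{\sum d_i}{k}\le h^{-k}e^{h(k+1)}e^{h\sum(d_i-1)}
\]
such trees. Each has degree $1+\sum(d_i-1)$, so the last factor is absorbed by passing from $\rho$ to $\rho e^{-h}$. Summing over the degrees and the $k+1$ positions gives (1). \qed

\subsection{Proof of Lemma \ref{mult}}
For a series $f(V,y)$ put
\[
|f|=\sum_bf^s_{0b},\qquad|f|_m=\frac1{I_mr_{s,m}}\sum_bb_mf^s_{0b}.
\]
Then $|fg|\le|f||g|$ and $|fg|_m\le|f||g|_m+|f|_m|g|$. Let $\zeta^\circ_{i,\ell}=\zeta_{i,\ell}(V^s,0)$, which is real. Since $\omega_{i,k}=I_k^{-1}\partial_{y_k}Z_i$, hypothesis \eqref{Z} gives
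\begin{equation}\label{zeta}
|\zeta_{i,\ell}-\zeta^\circ_{i,\ell}|\le\frac{3\gamma_s}{\gamma_i},\qquad
|\zeta_{i,\ell}|_m\le\frac1{\gamma_i}\sum_k\frac{|\ell_k|}{I_kr_{s,k}}\,a^i_{mk},\qquad\sum_ka^i_{mk}\le\gamma_s ,
\end{equation}
where $a^i_{mk}=(I_mr_{s,m})^{-1}\sum_{|b|\ge2}b_mb_k(Z_i)^s_{0b}$.

Suppose that multipliers $f_\ell(V,y)$ satisfy
\begin{equation}\label{crit}
|f_\ell|\le p(\ell),\qquad|f_\ell|_m\le p(\ell)\sum_{i\le s}|\zeta_{i,\ell}|_m .
\end{equation}
We claim that $\|\sum_\ell f_\ell F_\ell e^{\ii\ell\cdot\theta}\|^\rho_{s,w}\le C\|pF\|^\rho_{s,w}$. Only the terms in which the factor $b_m$ falls on $f_\ell$ need an argument. By \eqref{zeta} and Lemma \ref{norms}(1), they contribute at most
\[
\sum_{i\le s}\frac1{\gamma_i}\sum_ka^i_{mk}\,\frac1{I_kr_{s,k}}\sum_{\ell,b}|\ell_k|\frac{p(\ell)F^s_{\ell b}}{w_\ell}\le C\sum_{i\le s}\frac{\gamma_s}{\gamma_i}\,\|pF\|^\rho_{s,w}.
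\]
This proves the claim.

The functions $e^{-\zeta^2}$ and $(1-e^{-\zeta^2})/\zeta$ are entire and bounded on horizontal strips. Expanding them at $\zeta^\circ_{s,\ell}$ gives \eqref{crit} with $p=C$. This proves the bounds for $P_s^\flat$ and $\gamma_s\chi_s$. Finally, \eqref{zeta} gives
\[
\big|e^{-\zeta_{i,\ell}^2}\big|\le\exp\big(-\tfrac12(\zeta_{i,\ell}^\circ)^2+27(\gamma_s/\gamma_i)^2\big).
\]
The bound for $|e^{-\zeta_{i,\ell}^2}|_m$ is the same, multiplied by $(2|\zeta_{i,\ell}^\circ|+6)|\zeta_{i,\ell}|_m$. Taking the product over $j\le i<s$, we obtain \eqref{crit} for $\Psi_{j,s}$, with $p=C|\ell|^2\pi_{j,s}^2$. \qed

\subsection{Proof of Lemma \ref{initial}}
By \eqref{g} and Markov's inequality, the bounds on the $g_n$ fail with probability at most $C\beta^\tau$. We work on the event where they hold. Put $\lambda_n=C_1\sqrt{I_n}/v_n$, where $C_1$ is a large absolute constant. Then
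\begin{equation}\label{pair}
\lambda_n^2\la n^{1.9}\le C\beta^{0.09}\quad\text{and}\quad\lambda_n^2\la n^{1.9}\le1 .
\end{equation}

\textbf{Step 1: the size of each Fourier mode.} Let
\[
X_{m\ell}=\frac1{I_m}\sum_b\Big(\frac{b_m}{r_{0,m}}+|\ell_m|\Big)R^0_{\ell b},\qquad c_{m\ell}=\sum_{\alpha:\,\ell(\alpha)=\ell}c_{m\alpha}.
\]
By \eqref{cma}, $\sum_\ell c_{m\ell}^\sigma\le C$. Expand $z^\alpha=\prod_n(I_n(1+y_n))^{\alpha_n/2}e^{\ii\ell\cdot\theta}$, using the majorant $(1-y_n)^{-\alpha_n/2}$ and $r_{0,n}e^2<1/2$. This costs a factor $C^{|\alpha|}$, which the choice of $C_1$ absorbs. We obtain
\[
X_{m\ell}\le C\sum_{\alpha:\,\ell(\alpha)=\ell}c_{m\alpha}\,e^{-3|\alpha|}\,\lambda^\alpha\lambda_m^{-2}\,\frac{\vartheta(\alpha)}{\varpi_m(\alpha)} .
\]
Here $\vartheta(\alpha)$ is the maximum of $\la n^{\kappa/2}$ over $\ell_n\ne0$ and of $\la n^\kappa$ over $\ell_n=0\ne\alpha_n$. Since $\alpha$ is resonant, $e^{-|\alpha|}\le e^{-\sqrt{|\Delta(\ell)|}}$. Write $\Theta_\ell=\lambda^{|\ell|}e^{-\sqrt{|\Delta(\ell)|}}$.

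If $\ell_m\ne0$, we discard the paired legs by \eqref{pair} and get
\begin{equation}\label{off}
X_{m\ell}\le Cc_{m\ell}\,\Theta_\ell\,\lambda_m^{-2}N(\ell)^{0.3}.
\end{equation}
If $\ell_m=0$ and $\alpha_m\ne0$, remove one pair of legs at $m$, which cancels $\lambda_m^{-2}$. Let $M$ be the largest size of a remaining leg. Then $\la m\le\varpi_m(\alpha)(|\alpha|M)^3$, and therefore
\[
\la m^{2\tau}\vartheta(\alpha)\le\max\{\la m,M\}^{\kappa+2\tau}\le\varpi_m(\alpha)(|\alpha|M)^{1.9}.
\]
Either $M\le N(\ell)$, or $M$ is attained by a pair and \eqref{pair} applies. Hence
\begin{equation}\label{diag}
X_{m\ell}\le Cc_{m\ell}\la m^{-2\tau}\Theta_\ell N(\ell)^{1.9}\quad(\ell_m=0,\ \ell\ne0),\qquad X_{m0}\le C\beta^{0.09}.
\end{equation}

\textbf{Step 2: the weight.} Let $\bar c_\ell=\sup_mc_{m\ell}\la m^{-2}$. Then $\sum_\ell\bar c_\ell^\sigma\le C$ and $c_{m\ell}\le c_{m\ell}^\sigma\bar c_\ell^\tau\la m^{2\tau}$. Put $w^0_0=C_2\beta^{0.09}$ and, for $\ell\ne0$,
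\[
w^0_\ell=C_2\,\bar c_\ell^\tau\,\Theta_\ell\,h_\ell,\qquad h_\ell=N(\ell)^{1.9}+N(\ell)^{0.452}\max_{m:\,\ell_m\ne0}\lambda_m^{-2}.
\]
By \eqref{off} and \eqref{diag},
\[
\sum_\ell\frac{X_{m\ell}}{w^0_\ell}\le\frac C{C_2},\qquad\sum_{\ell:\,\ell_m\ne0}\frac{X_{m\ell}}{w^0_\ell}\le\frac C{C_2}\la m^{-0.15}.
\]
We have $\la m^\kappa W_{0,m}^{1/2}=\la m^{0.9}$ and $0.9+0.15>1$. So $\|R\|^2_{0,w^0}\le1$ if $C_2$ is large.

\textbf{Step 3: the weight is summable.} Define $p$ by $1/p=1-\tau/\sigma$, so that $1<p<1.002$. By H\"older's inequality,
\[
\sum_{\ell\ne0}w^0_\ell(1+|\ell|_*)^{30}\le CS^{1/p},\qquad S=\sum_\ell\big(\Theta_\ell h_\ell(1+|\ell|_*)^{30}\big)^p .
\]
The sum $S$ runs over $\ell\ne0$ with $\sum\ell_n=\sum n\ell_n=0$. The choice of $v_n$ gives exactly
\[
\lambda_n^p=\nu g_n^p/\la n,\qquad\nu=(C_1\sqrt{|\epsilon|})^p .
\]
Let $T_n=\nu\min\{\max\{g_n,1\},G_n\}^p/\la n$. These variables are independent. They satisfy the hypothesis of Lemma \ref{count} with $\nu_*=\nu|\epsilon|^{-0.002}$, and $\E T_n\le C\nu/\la n$.

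For $\ell_m\ne0$ we have, on our event,
\[
\lambda^{p|\ell|}\lambda_m^{-2p}\le\nu^{-2}N(\ell)^2\,T^{|\ell|}\max\{1,g_m^{-p}\}.
\]
The last factor costs only a constant in expectation. This follows from \eqref{g}, because $T_m$ takes its least value when $g_m<1$. Also $|\ell|(1+|\ell|_*)^{30p}\le C2^{|\ell|}N(\ell)^\tau$. So, by Lemma \ref{count}, the expectation of $S$ over our event is at most
\[
C\nu^{-2}\nu_*^3\sum_{N=2^kL}N^{2.454-2.49}\,\E\exp\Big(C\sum_{\la n<2N}T_n\Big).
\]
Since $T_n\le1$, the last expectation is at most $\prod_{\la n<2N}(1+C\nu/\la n)\le CN^{C\nu}$. For small $\epsilon_0$ this is at most $CN^\tau$. The whole sum is then at most $C|\epsilon|^{0.49}L^{-0.035}\le C\beta^{0.035}$.

By Markov's inequality, $S\le\beta^{0.02}$ outside an event of probability $C\beta^{0.015}$. In that case
\[
\sum_\ell w^0_\ell(1+|\ell|_*)^{30}\le C\beta^{0.02/p}+C\beta^{0.09}\le\beta^{1/100}.\tag*{\qed}
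\]

\end{document}
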